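\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.7cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}

\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\DF}{\mathrm{DF}}
\newcommand{\MNA}{M^{\mathrm{NA}}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Wr}{\operatorname{Wr}}
\newcommand{\Int}{\operatorname{int}}

\title[Real test configurations and cscK metrics]{K-stability for real test configurations does not imply the existence of a cscK metric}
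\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct smooth polarized varieties which are K-polystable with respect to all test configurations polarized by real classes, but carry no constant scalar curvature K\"ahler metric. This answers a question of Tian and Zhang in the negative. Examples exist in every dimension $n\ge7$, and for $n\ge20$ they can be chosen without holomorphic vector fields. The proof rests on a rigidity theorem for toric bundles over products of curves.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a smooth complex projective variety $X$ with an ample line bundle $L$. In the form given in \cite{Do}, the Yau--Tian--Donaldson conjecture predicted that $c_1(L)$ contains a constant scalar curvature K\"ahler (cscK) metric exactly when $(X,L)$ is K-polystable. The correspondence is now known for stronger notions of stability, by Boucksom--Jonsson \cite{BJ}, Darvas--Zhang \cite{DZ} and Trusiani \cite{Tr}. These notions require a uniform lower bound, or positivity on a completion of the space of test configurations.

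The original form is false. Apostolov, Calderbank, Gauduchon and T\o nnesen-Friedman \cite{ACGT1} observed that, on a ruled manifold, the Donaldson--Futaki invariant of a deformation to the normal cone can be positive at all rational values of the polarization parameter and vanish at an irrational one. Liu \cite{Liu} gave a fivefold with this behaviour and proved that it is K-polystable. Such an example becomes unstable again, in the sense that it is no longer polystable, once test configurations may carry real polarizations, as they do in \cite{DR,SD}. This led Tian and Zhang to ask the following.

\begin{question}[{\cite[Question 6.1]{TZ}}]
Suppose that $(X,L)$ is K-polystable with respect to all normal test configurations polarized by relatively semiample real classes. Does $c_1(L)$ contain a cscK metric?
\end{question}

We show that it need not, even if all relatively nef real classes are allowed. We call these \emph{real test configurations}; see \S\ref{notations} for the definitions.

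\begin{main}[Theorem \ref{seven}]\label{A}
For every $n\ge7$ there is a smooth polarized variety $(X,L)$ of dimension $n$ with the following properties.
\begin{enumerate}
\item Every real test configuration has $\DF\ge0$, and equality holds only for those of product type.
\item The class $c_1(L)$ contains no extremal K\"ahler metric.
\end{enumerate}
\end{main}

Automorphisms are not responsible for this failure.

\begin{main}[Theorem \ref{twenty}]\label{B}
For every $n\ge20$ there is a smooth polarized variety $(Y,L)$ of dimension $n$ with $H^0(Y,T_Y)=0$ such that $\DF>0$ for every nontrivial real test configuration, while $c_1(L)$ contains no cscK metric.
\end{main}

We make no claim that these dimensions are the smallest possible.

The varieties in Theorem \ref{A} are toric bundles over products of curves. Such a bundle is described by a polytope $P$ with weights, and carries a linear functional $\cF$ on convex functions on $P$, as in \cite{Do,ACGT2}. Real polarizations allow piecewise affine functions with irrational constant terms, but the slopes remain rational. We start from an interval on which $\cF$ vanishes at an irrational crease, as in \cite{ACGT1,Liu}, and pass to a truncated cone over it. The crease becomes a line of irrational \emph{direction}.

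The main work is to exclude test configurations which do not respect the torus action. We do this for arbitrary models, with no nefness assumption.

\begin{main}[Theorem \ref{rigid}]\label{C}
Let $(X,L)$ be the toric bundle attached to a full and semistable weighted polytope. Then $\MNA\ge0$ on all models of $(X,L)$. If $\MNA$ vanishes on a model, then the components of positive mass of its central fibre are toric, and they define a convex piecewise affine function $u$ with rational slopes and $\cF(u)=0$.
\end{main}

We regard $\MNA$ as a derivative of the volume, as in \cite{Li,DL}, and degenerate filtrations to torus-invariant ones, as in \cite{Sz,CS}. Each monomial order gives a concave function $g$ on $P$. Using Wronskians along the fibres, we write $\MNA$, up to a positive factor, as $\cF(-g)$ plus nonnegative terms. The terms coming from the base curves can vanish for all orders only if $g$ is independent of the order. What then remains is the entropy of a log canonical pair, whose vanishing makes the valuations toric.

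\subsection*{Outline of this paper}
In \S\ref{notations} we fix notation for models and toric bundles. In \S\ref{transforms} we estimate derivatives of the volume, and in \S\ref{vanishing} we deduce Theorem \ref{C}. The polytopes are constructed in \S\ref{polytopes}. Theorems \ref{A} and \ref{B} are proved in \S\ref{versus}.

\section{Notations}\label{notations}

We work over $\mathbb C$. Let $X$ be smooth and projective of dimension $n$, and let $L$ be an ample $\Q$-divisor. Put $S=-nK_X\cdot L^{n-1}/L^n$. The integer $m$ is always sufficiently divisible. Test configurations are normal and projective, and are compactified trivially over $\infty\in\PP^1$. We omit pullbacks from $X$ in the notation.

\begin{de}
A \emph{model} $(\cX,\cL)$ consists of a smooth test configuration $\cX$ dominating $X\times\PP^1$, whose central fibre $\cX_0=\sum_i b_iE_i$ has simple normal crossing support, and a class
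\[
\cL=L+\sum_i b_ic_iE_i,\qquad c_i\in\R .
\]
A \emph{real test configuration} is a test configuration with a relatively nef $\R$-Cartier numerical class whose pullback to some equivariant resolution is a model. It is of \emph{product type} (resp.\ \emph{trivial}) if, on a common resolution, its class agrees with that of a product (resp.\ the trivial) test configuration up to a real multiple of the central fibre.
\end{de}

For a real test configuration put $K^{\log}=K_{\cX/\PP^1}+\cX_{0,\mathrm{red}}-\cX_0$ and
\begin{equation}\label{defM}
\MNA=\frac1{L^n}\Bigl(K^{\log}\cdot\cL^n+\frac{S}{n+1}\cL^{n+1}\Bigr),\qquad
\DF=\MNA+\frac{(\cX_0-\cX_{0,\mathrm{red}})\cdot\cL^n}{L^n}.
\end{equation}
These are the usual intersection formulas \cite{BHJ,DR,SD}. We have $\DF\ge\MNA$, and $\MNA$ is invariant under birational pullback.

Consider a model. Let $v_i$ be the restriction of $b_i^{-1}\operatorname{ord}_{E_i}$ to $\mathbb C(X)$, and let $A_i=A_X(v_i)$ be its log discrepancy. By \cite[\S4]{BHJ}, $v_i$ is divisorial or trivial, it determines $E_i$, and $K^{\log}=K_X+\sum b_iA_iE_i$. Adding a multiple of $\cX_0$, we always assume that all $c_i>0$. For $0\ne s\in H^0(X,mL)$ set
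\[
\chi_c(s)=\min_i\,(v_i(s)+mc_i),
\]
where $v_i(s)$ is computed in a local trivialization. The spaces $F^\lambda=\{\chi_c\ge\lambda\}$ form a multiplicative, linearly bounded filtration. The sections of $\lfloor m\cL\rfloor$ form the space $\bigoplus_{\lambda\in\Z_{\ge0}}t^{-\lambda}F^\lambda H^0(X,mL)$, where $t$ is the coordinate on $\PP^1$. Hence
\begin{equation}\label{defW}
W(L,c):=\lim_{m\to\infty}\frac1{m^{n+1}}\int_0^\infty\dim F^\lambda H^0(X,mL)\,d\lambda=\frac{\vol(\cL)}{(n+1)!}.
\end{equation}

The volume is of class $C^1$ on the big cone, with differential $(n+1)\cL^n$ at a nef and big class $\cL$ \cite[Theorem A]{BFJ}. So $W$ is a $C^1$ function of $c$ and of the numerical class of $L$. Write $dW(H,c')$ for its derivative at $(L,c)$ in the direction $(H,c')$. We call $\mu_i=\partial W/\partial c_i\ge0$ the \emph{mass} of $E_i$; the masses add up to $L^n/n!$. With $A=(A_i)$, define
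\begin{equation}\label{MW}
\frac{L^n}{n!}\,\MNA(\cX,\cL)=dW(K_X,A)+S\,W(L,c).
\end{equation}
If $\cL$ is relatively nef, then it is nef and big, because all $c_i>0$. In that case \eqref{MW} agrees with \eqref{defM}, and $n!\mu_i=b_iE_i\cdot\cL^n$.

\begin{de}
A \emph{weighted polytope} $\cP$ consists of a Delzant polytope $P\subset\R^r$ with rational vertices, rational affine functions $\ell_j=\langle a_j,\cdot\rangle+e_j$ which are positive on $P$, and numbers $\kappa_j\in\Q_{>0}$, for $1\le j\le N$. Put $n(\cP)=r+N$, $p=\prod_j\ell_j$ and
\[
\cF(u)=\int_{\partial P}u\,p\,d\sigma-\int_Pu\,\Bigl(S(\cP)+\sum_j\frac{\kappa_j}{\ell_j}\Bigr)p\,dx .
\]
Here $d\sigma$ is the lattice measure on the facets, and $S(\cP)\in\Q$ is determined by $\cF(1)=0$. We say that $\cP$ is
\begin{itemize}
\item \emph{full} if the $a_j$ span $\R^r$;
\item \emph{semistable} if $\cF(u)\ge0$ for all continuous convex $u$;
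\item \emph{rationally stable} if it is semistable and $\cF(u)>0$ for every non-affine convex piecewise affine $u$ with rational slopes and real constant terms.
\end{itemize}
\end{de}

Multiplying all pairs $(\ell_j,\kappa_j)$ by a positive integer only rescales $\cF$. We may thus assume that $a_j\in\Z^r$ and $\kappa_j\in2\Z$. Choose a curve $C_j$ with $\deg K_{C_j}=\kappa_j$ and a point $q_j\in C_j$, and put $B=\prod C_j$. There is a principal $\mathbb G_m^r$-bundle on $B$ whose line bundle for the character $x\in\Z^r$ is $\boxtimes_j\mathcal O(\langle a_j,x\rangle q_j)$. Let $\pi\colon X\to B$ be the associated bundle whose fibre is the toric manifold of $P$. It has dimension $n=n(\cP)$.

Write $P=\bigcap_k\{f_k\ge0\}$, where $f_k=\langle\nu_k,\cdot\rangle+h_k$ and the $\nu_k$ are the primitive inner normals. Let $D=\sum D_k$ be the fibrewise toric boundary, and let $Z_j\subset X$ be the fibre over $q_j$. The characters give rational functions $z^x$ with
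\[
\operatorname{div}z^x=\sum_k\langle\nu_k,x\rangle D_k+\sum_j\langle a_j,x\rangle Z_j .
\]
The $\Q$-divisor $L=\sum h_kD_k+\sum e_jZ_j$ is ample, because all $\ell_j$ are positive on $P$. We call $(X,L)$ the \emph{toric bundle attached to $\cP$}. We have
\begin{equation}\label{sections}
H^0(X,mL)=\bigoplus_{x\in mP\cap\Z^r}z^x\cdot\bigotimes_jH^0\bigl(C_j,\,m\ell_j(x/m)\,q_j\bigr),\qquad K_X\equiv-D+\sum_j\kappa_jZ_j .
\end{equation}
In particular $L^n=n!\int_Pp\,dx$. Differentiating this in the direction $K_X$ gives $S=S(\cP)$.

We use one analytic result, due to Jubert \cite{Ju}: if $c_1(L)$ contains an extremal metric, then the polytope is weighted uniformly K-stable. When $\cF$ vanishes on affine functions, the functional of \cite{Ju} is a positive multiple of $\cF$. We only need the following consequence.

\begin{fact}[\cite{Ju}]\label{jubert}
Suppose that $\cF$ vanishes on affine functions and that $c_1(L)$ contains an extremal K\"ahler metric. Then $\cF(u)>0$ for every continuous convex function $u$ on $P$ which is not affine.
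\end{fact}

\section{Concave Transforms and Wronskians}\label{transforms}

In this section and the next, $(X,L)$ is the toric bundle attached to $\cP$, and $(\cX,\cL)$ is an arbitrary model.

An \emph{order} $\prec$ is the lexicographic order on $\Z^r$ given by an ordered basis of the rational linear forms. Fix an order. Let $s=\sum\varphi_xz^x\ne0$, where the $\varphi_x$ are regular functions on $\prod(C_j\setminus\{q_j\})$. Put
\[
\operatorname{in}(s)=(x,\alpha)\in\Z^r\times\Z^N,
\]
where $x$ is the $\prec$-smallest weight occurring in $s$, and $\alpha$ is the lexicographically largest vector of pole orders at $(q_1,\dots,q_N)$ occurring in $\varphi_x$. This map is additive on products. On a space of dimension $d$ it takes exactly $d$ values. By \eqref{sections} and Riemann--Roch, the corresponding Okounkov body of $L$ is
\[
\Delta=\{(x,\alpha): x\in P,\ 0\le\alpha_j\le\ell_j(x)\}.
\]

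Set $\gamma_m(y)=\max\{\chi_c(s):s\in H^0(X,mL),\ \operatorname{in}(s)=y\}$. This function is superadditive, and $\dim F^\lambda H^0(X,mL)=\#\{y:\gamma_m(y)\ge\lambda\}$. By \cite{BC,WN}, there is a bounded concave function $G$ on $\Int\Delta$ such that
\begin{equation}\label{transform}
\gamma_m(y)\le mG(y/m),\qquad \gamma_m(y_m)/m\to G(y_\infty)\ \text{ if }\ y_m/m\to y_\infty\in\Int\Delta .
\end{equation}
For $\theta\in(0,1)^N$ put
\[
G^\theta(x)=G\bigl(x,\theta_1\ell_1(x),\dots,\theta_N\ell_N(x)\bigr),\qquad g(x)=g_\prec(x)=\int_{(0,1)^N}G^\theta(x)\,d\theta .
\]
Each $G^\theta$ is concave, and hence so is $g$. Being bounded, $g$ extends continuously to $P$ \cite[Theorem 10.3]{Ro}. By \eqref{defW} and \eqref{transform},
\begin{equation}\label{Wg}
W(L,c)=\int_Pg\,p\,dx .
\end{equation}
The same construction applies to $L+\epsilon Z_j$, where $\ell_j$ is replaced by $\ell_j+\epsilon$. It also applies to $L-\epsilon D$, where $P$ is replaced by $P_\epsilon=\bigcap_k\{f_k\ge\epsilon\}$. Here $\epsilon>0$ is small and rational.

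\begin{lem}\label{base}
For every order and every $j$, we have $dW(Z_j,0)\ge\int_Pg\,\ell_j^{-1}p\,dx$.
\end{lem}

\begin{proof}
Let $G_\epsilon$ be the transform for $(L+\epsilon Z_j,c)$. A section of $\epsilon mZ_j$ has $v_i\ge0$, so multiplying by it does not decrease $\chi_c$. Use sections pulled back from $C_j$ with pole order $\lfloor\theta_j\epsilon m\rfloor$ at $q_j$. Then \eqref{transform} gives $G_\epsilon^\theta\ge G^\theta$. Therefore $W(L+\epsilon Z_j,c)\ge\int_Pg\,(1+\epsilon/\ell_j)\,p\,dx$.
\end{proof}

For the direction $-D$ we use generalized Wronskians. Let $\vartheta_l=z_l\,\partial/\partial z_l$, for $1\le l\le r$. These form a basis of the derivations of $\mathbb C(X)$ over $\mathbb C(B)$. For $d\ge0$, put $R=\binom{d+r}{r}$ and $e=Rd/(r+1)$, and define
\[
\Wr(s_1,\dots,s_R)=\det\bigl(\vartheta^\beta s_a\bigr)_{|\beta|\le d,\ 1\le a\le R}.
\]

\begin{lem}\label{wronskian}
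If $s_1,\dots,s_R\in H^0(X,mL)$, then $\Wr(s_1,\dots,s_R)$ is a section of $RmL-eD$. For every divisorial valuation $v$, this section satisfies
\[
v(\Wr)\ge\sum_av(s_a)-eA_X(v).
\]
\end{lem}

\begin{proof}
Let $\eta=\bigwedge_l dz_l/z_l$. It is a rational section of $K_{X/B}$ with divisor $-D$. Let $\delta=(\delta_1,\dots,\delta_r)$ be another basis of the relative derivations, and form $\Wr_\delta$ from the ordered monomials in $\delta$. The transition matrix between the two sets of monomials is block triangular. Its diagonal blocks are the symmetric powers, of degrees $0,\dots,d$, of the transition matrix from $\vartheta$ to $\delta$. Thus
\[
\Wr_\delta=\eta(\delta)^e\,\Wr .
\]
Also, multiplying all $s_a$ by one function $\varphi$ multiplies $\Wr_\delta$ by $\varphi^R$. Taking for $\delta$ a local frame of $T_{X/B}$, and for $\varphi$ a local equation of $mL$, proves the first assertion.

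For the second, we may assume that $v=\operatorname{ord}_E$, where $E$ is a prime divisor on a smooth birational model $X'$. Work at the generic point of $E$. The relative derivations lying in $T_{X'}(-\log E)$ form a saturated submodule. Let $\delta$ be a basis of it, and complete it by $\delta'$ to a basis of $T_{X'}(-\log E)$.

Let $\omega$ generate $K_B$ near the image of the generic point of $E$. The function
\[
(\eta\wedge\pi^*\omega)(\delta,\delta')=\eta(\delta)\cdot\pi^*\omega(\delta')
\]
has valuation $A_X(v)-v(D)$, and its second factor is regular. Hence $v(\eta(\delta))\le A_X(v)-v(D)$. Logarithmic derivations do not decrease $v$, so the valuation of the function $\Wr_\delta$ is at least the sum of the valuations of the functions $s_a$. Dividing by $\eta(\delta)^e$ and passing to local trivializations gives the assertion.
\end{proof}

\begin{prop}\label{fibre}
For every order, we have $dW(-D,A)\ge-\int_{\partial P}g\,p\,d\sigma$.
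\end{prop}

\begin{proof}
For a vertex $o$ of $P$, let
\[
\Sigma_o=\Bigl\{y\in\R^r:\ \langle\nu_k,y\rangle\ge-1\text{ for each }k,\ \ \sum_k\langle\nu_k,y\rangle\le1\Bigr\},
\]
where $k$ runs over the $r$ facets through $o$. This is a unimodular simplex dilated by $r+1$, with barycentre $0$.

Let $\epsilon$ be small and $x\in\Int P_\epsilon$. The facets within distance $O(\epsilon)$ of $x$ have a common vertex $o$, and for this vertex $x+\epsilon\Sigma_o\subset\Int P$. Let $G_\epsilon$ and $g_\epsilon$ be the transforms for $(L-\epsilon D,c+\epsilon A)$. We claim that
\begin{equation}\label{average}
g_\epsilon(x)\ge\frac1{|\Sigma_o|}\int_{\Sigma_o}g(x+\epsilon y)\,dy .
\end{equation}

Fix $\theta$, and put $d=(r+1)\epsilon m$, so that $e=\epsilon Rm$. Let $x_1,\dots,x_R$ be the lattice points of $\lfloor mx\rfloor+\epsilon m\Sigma_o$, and put
\[
y_a=\bigl(x_a,\ (\lfloor\theta_j\,m\ell_j(x_a/m)\rfloor)_j\bigr).
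\]
For large $m$, choose $s_a\in H^0(X,mL)$ with $\operatorname{in}(s_a)=y_a$ and $\chi_c(s_a)=\gamma_m(y_a)$.

No nonzero polynomial of degree at most $d$ vanishes at all the $x_a$. So $\det(x_a^\beta)\ne0$, and consequently $\operatorname{in}(\Wr)=\sum_ay_a$. By Lemma \ref{wronskian}, $\Wr$ is a section of $Rm(L-\epsilon D)$ with $\chi_{c+\epsilon A}(\Wr)\ge\sum_a\gamma_m(y_a)$. Therefore
\[
G_\epsilon\Bigl(\frac1{Rm}\sum_ay_a\Bigr)\ge\frac1R\sum_a\frac{\gamma_m(y_a)}m .
\]
As $m\to\infty$, the left side tends to $G_\epsilon^\theta(x)$. The right side tends to the average of $G^\theta$ over $x+\epsilon\Sigma_o$. Integration in $\theta$ proves \eqref{average}.

A bounded concave function on $P$ has integrable gradient. Continuity of translations in $L^1$ then gives, uniformly for bounded $y$,
\[
\int_{\{x\,:\,x,\ x+\epsilon y\in P\}}\bigl|g(x+\epsilon y)-g(x)-\epsilon\langle\nabla g(x),y\rangle\bigr|\,dx=o(\epsilon).
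\]
There are finitely many $\Sigma_o$, and each has barycentre $0$. So \eqref{average} and the continuity of $g$ yield
\[
W(L-\epsilon D,c+\epsilon A)\ge\int_{P_\epsilon}g\,p\,dx-o(\epsilon)=W(L,c)-\epsilon\int_{\partial P}g\,p\,d\sigma-o(\epsilon).\qedhere
\]
\end{proof}

\section{Models with Vanishing Mabuchi Functional}\label{vanishing}

For $\xi\in\Q^r$, let $v_\xi$ be the valuation with $v_\xi(\sum\varphi_xz^x)=\min\{\langle\xi,x\rangle:\varphi_x\ne0\}$, where $\varphi_x\in\mathbb C(B)$. We call these valuations \emph{toric}. Since $D$ has simple normal crossings, a divisorial valuation $v$ with rational values satisfies $A_X(v)\ge v(D)$, with equality exactly when it is monomial with respect to $D$, that is, toric.

\begin{thm}\label{rigid}
Suppose that $\cP$ is full and semistable. Then $\MNA(\cX,\cL)\ge0$ for every model. Suppose that equality holds, and let $I=\{i:\mu_i>0\}$. Then $v_i=v_{\xi_i}$ is toric for every $i\in I$, and for every order
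\[
g(x)=\min_{i\in I}\bigl(\langle\xi_i,x\rangle+v_i(L)+c_i\bigr),\qquad\cF(-g)=0 .
\]
\end{thm}

\begin{proof}
\emph{Step 1: semistability.} By \eqref{MW}, \eqref{sections} and \eqref{Wg}, for every order,
\begin{equation}\label{decomposition}
\begin{split}
\frac{L^n}{n!}\MNA={}&\cF(-g_\prec)+\Bigl(dW(-D,A)+\int_{\partial P}g_\prec\,p\,d\sigma\Bigr)\\
&+\sum_j\kappa_j\Bigl(dW(Z_j,0)-\int_Pg_\prec\,\ell_j^{-1}p\,dx\Bigr).
\end{split}
\end{equation}
All terms are nonnegative, by the hypothesis, Proposition \ref{fibre} and Lemma \ref{base}.

Assume from now on that $\MNA=0$. Then every term vanishes for every order. In particular, the numbers
\begin{equation}\label{moments}
\int_Pg_\prec\,p\,dx\qquad\text{and}\qquad\int_Pg_\prec\,\ell_j^{-1}p\,dx\quad(1\le j\le N)
\end{equation}
do not depend on $\prec$.

\emph{Step 2: $g_\prec$ does not depend on $\prec$.} Let $U\subset P$ be a finite union of polytopes. Let $V_{m,U}$ be the sum of the weight spaces in \eqref{sections} with $x\in mU$, and put
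\[
w_m(U)=\frac1{m^{n+1}}\int_0^\infty\dim(F^\lambda\cap V_{m,U})\,d\lambda .
\]
The initial weight of a nonzero element of $V_{m,U}$ lies in $mU$. Hence, for every order,
\begin{equation}\label{upper}
\limsup_{m\to\infty}w_m(U)\le\int_Ug_\prec\,p\,dx .
\end{equation}
Call $U$ \emph{$\prec$-tight} if $w_m(U)$ converges to the right side.

If $a$ is the first linear form defining $\prec$, then $U=P\cap\{a\ge t\}$ is $\prec$-tight. Indeed, a section lies in $V_{m,U}$ exactly when its initial weight lies in $mU$. Moreover, linear algebra gives
\[
w_m(U\cap U')+w_m(U\cup U')\ge w_m(U)+w_m(U').
\]
Together with \eqref{upper}, this shows that an intersection of two $\prec$-tight sets is $\prec$-tight.

Fix an order $\prec$, a sign, and an index $j$ with $a_j\ne0$. Put $U_t=P\cap\{\pm(\ell_j-t)\ge0\}$, and let $\prec'$ be an order whose first form is $\pm a_j$. Since $U_t$ is $\prec'$-tight, \eqref{upper} shows that the continuous function
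\[
\psi(t)=\int_{U_t}(g_\prec-g_{\prec'})\,p\,dx
\]
is nonnegative. By Fubini's theorem and \eqref{moments},
\[
\int_0^\infty\psi(t)\,\frac{dt}{t^2}=\mp\int_P(g_\prec-g_{\prec'})\,\ell_j^{-1}p\,dx=0 .
\]
Thus $\psi=0$, and every $U_t$ is $\prec$-tight.

It follows that all finite intersections of such sets are tight for all orders. So the integral of $g_\prec\,p$ over any of them is independent of $\prec$. As $\cP$ is full, they include arbitrarily small neighbourhoods of every point. Therefore $g_\prec=g$ is independent of $\prec$.

\emph{Step 3: the valuations are toric.} Write $v(D_k)$ for the vector $(v_i(D_k))_i$. The filtration attached to $(L-\epsilon D_k,\,c+\epsilon v(D_k))$ is the restriction of $F$ to $V_{m,U}$, where $U=P\cap\{f_k\ge\epsilon\}$. This set is tight for an order with first form $\nu_k$. By Step 2,
\[
dW(-D_k,v(D_k))=-\int_{P\cap\{f_k=0\}}g\,p\,d\sigma ,
\]
with the same $g$ for all $k$. Summing over $k$, we find that the second term of \eqref{decomposition} equals
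\[
\sum_i\mu_i\bigl(A_i-v_i(D)\bigr).
\]
It vanishes, so $v_i=v_{\xi_i}$ is toric for all $i\in I$.

\emph{Step 4: the formula for $g$.} For two sections $s,s'$ of the same degree, we have $\chi_{(c+c')/2}(ss')\ge\chi_c(s)+\chi_{c'}(s')$. By \eqref{transform}, $W(L,c)$ is therefore concave in $c$. It is also nondecreasing in each $c_i$. Since $\mu_i=0$ for $i\notin I$, adding the same positive constant to all these $c_i$ does not change $W$. Hence it does not change $g$.

If the constant is large, the minimum defining $\chi_c$ is always attained in $I$, because $v_i(s)=O(m)$ on $H^0(X,mL)\setminus\{0\}$. For the resulting filtration,
\[
\gamma_m(x,\alpha)=\min_{i\in I}\bigl(\langle\xi_i,x\rangle+mv_i(L)+mc_i\bigr).
\]
This gives the formula for $g$. The equality $\cF(-g)=0$ was obtained in Step 1.
\end{proof}

\begin{cor}\label{polystable}
Suppose that $\cP$ is full and rationally stable.
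\begin{enumerate}
\item A model with $\MNA=0$ has exactly one component of positive mass, and its valuation is some $v_\xi$. If the model is relatively nef and $\xi\in\Z^r$, then it is of product type. It is trivial if moreover $\xi=0$.
\item Every real test configuration has $\DF\ge0$, and equality holds only for those of product type.
\end{enumerate}
\end{cor}

\begin{proof}
(1) By Theorem \ref{rigid} and rational stability, $g$ is affine. So it equals the affine function belonging to one index $i_0\in I$. Then $W$ equals the value \eqref{defW} for the larger filtration defined by $i_0$ alone. Increasing any other $c_i$ thus leaves $W$ unchanged, and $I=\{i_0\}$. Put $\xi=\xi_{i_0}$.

Suppose that $\cL$ is relatively nef and $\xi\in\Z^r$. Let $\cX_\xi$ be the product test configuration whose central fibre has valuation $v_\xi$. After a birational pullback, there is a morphism $f\colon\cX\to\cX_\xi$, and $E_{i_0}$ is the strict transform of the central fibre.

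The class $\cL_\xi=f_*\cL$ is the product polarization plus a multiple of the fibre. After adding a further multiple of the fibre to both classes, it is ample. Its sections are computed by the filtration defined by $i_0$ alone, so $\vol(\cL_\xi)=\vol(\cL)$.

By the negativity lemma, $E=f^*\cL_\xi-\cL$ is effective. Subtracting a nonzero effective $\R$-divisor from a nef and big one strictly decreases the volume \cite[Theorem A]{FKL}. Hence $E=0$.

(2) We have $\DF\ge\MNA\ge0$. Suppose that $\DF=0$, and apply (1) to a resolution. The component of positive mass is not exceptional, so \eqref{defM} shows that it has multiplicity one. Thus $v_\xi$ takes integer values, and $\xi\in\Z^r$.
\end{proof}

\section{Construction of the Polytopes}\label{polytopes}

We need a full and rationally stable weighted polytope for which $\cF$ vanishes on some non-affine convex function.

Let $Z$ be a finite union of hyperplanes. We say that $\cP$ is \emph{stable off $Z$} if it is semistable and every convex piecewise affine $u$ with $\cF(u)=0$ is locally affine on $\Int P\setminus Z$. If no hyperplane of $Z$ has a rational normal vector, this implies rational stability. Indeed, a non-affine convex piecewise affine function with rational slopes bends along an open piece of a hyperplane with rational normal.

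We begin with intervals. For smooth functions $w>0$ and $\Lambda$ on $[\tau_0,\tau_1]$, put
\begin{equation}\label{interval}
\cF_0(u)=u(\tau_0)w(\tau_0)+u(\tau_1)w(\tau_1)-\int_{\tau_0}^{\tau_1}u\,\Lambda\,w\,d\tau .
\end{equation}
Its \emph{profile} is $\Phi(\rho)=\cF_0((\rho-\tau)_+)$. This is the solution of
\[
\Phi''=-\Lambda w,\qquad\Phi(\tau_0)=0,\qquad\Phi'(\tau_0)=w(\tau_0).
\]

\begin{lem}\label{profile}
The functional $\cF_0$ vanishes on affine functions if and only if $\Phi(\tau_1)=0$ and $\Phi'(\tau_1)=-w(\tau_1)$. Assume this.
\begin{enumerate}
\item If $\Phi\ge0$, then $\cF_0\ge0$ on continuous convex functions. A convex piecewise affine $u$ with $\cF_0(u)=0$ can then bend only at zeros of $\Phi$.
\item If $\Lambda>0$, then $\Phi>0$ on $(\tau_0,\tau_1)$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $\Phi(\tau_1)=\cF_0(\tau_1-\tau)$ and $\Phi'(\tau_1)=\cF_0(1)-w(\tau_1)$. A convex piecewise affine function is an affine function plus a nonnegative combination of functions $(\rho-\tau)_+$. Such functions approximate every continuous convex function uniformly, which gives (1). In case (2), $\Phi$ is strictly concave and vanishes at both ends.
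\end{proof}

The next construction is the polytope form of the Calabi ansatz, cf.\ \cite{ACGT1,ACGT2}. Let $\cP_1,\dots,\cP_k$ be weighted polytopes whose polytopes $P_i$ have integral vertices. Denote their data by $p_i,n_i,S_i,\cF_i$. Let $t_i(\tau)$ be rational affine functions of slope $\pm1$ which are positive on an interval $[\tau_0,\tau_1]$ with rational ends. The \emph{suspension} has polytope
\[
P=\{(\tau,\,t_1(\tau)y_1,\dots,t_k(\tau)y_k):\ \tau\in[\tau_0,\tau_1],\ y_i\in P_i\}.
\]
Each pair $(\ell,\kappa)$ of $\cP_i$ contributes the pair $(t_i(\tau)\ell(y_i),\kappa)$, whose first entry is affine on $P$. The polytope $P$ is Delzant, because the normals at each vertex form an integral block triangular matrix with unimodular diagonal blocks.

We allow $\cP_i$ to be a point with the single pair $(1,\kappa)$. We denote it by $\mathrm{pt}_\kappa$; it has $n_i=1$, $S_i=-\kappa$ and $\cF_i=0$.

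To the suspension $\cP$ we attach the functional \eqref{interval} with
\begin{equation}\label{radial}
w=\prod_it_i^{n_i},\qquad\Lambda=S(\cP)-\sum_i\frac{S_i}{t_i}.
\end{equation}

\begin{lem}\label{suspension}
We have $\cF_0(1)=0$. Suppose that $\cF_0(\tau)=0$, that the profile $\Phi$ is nonnegative with finitely many zeros, and that each $\cP_i$ is stable off $Z_i$. Then the following hold.
\begin{enumerate}
\item The suspension is stable off the union of the hyperplanes $\{\tau=\rho\}$, where $\rho$ is an interior zero of $\Phi$, and the hyperplanes $\{y_i\in Z_i\}$.
\item If $\Phi(\rho)=0$, then $\cF((\rho-\tau)_+)=0$. If $\cF_i(u)=0$, then $\cF(t_i(\tau)u(y_i))=0$.
\end{enumerate}
\end{lem}

\begin{proof}
In the coordinates $(\tau,y)$, we have $p\,dx=w\,d\tau\prod_ip_i\,dy_i$. On a facet coming from $P_i$, the measure $p\,d\sigma$ is obtained from this by replacing $dy_i$ with $t_i^{-1}d\sigma_i$. Therefore
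\[
\cF(u)=\int\cF_0(u)\prod_ip_i\,dy_i+\sum_i\int\cF_i(u)\,\frac{w}{t_i}\,d\tau\prod_{l\ne i}p_l\,dy_l ,
\]
where $\cF_0$ acts in the variable $\tau$ and $\cF_i$ acts in the variable $y_i$. This gives $\cF_0(1)=0$ and (2).

Each slice on which these functionals act is affinely embedded in $P$. So all the integrands are nonnegative when $u$ is convex. If moreover $\cF(u)=0$, they vanish identically, by continuity.

Let such a $u$ be piecewise affine, and take an interior point outside the listed hyperplanes. Near this point, $u$ is affine along each slice through it. The directions of the slices span the whole space, so the convex function $u$ is differentiable at the point. Being piecewise affine, it is affine nearby. This proves (1).
\end{proof}

\begin{prop}\label{first}
There is a full and rationally stable weighted polytope with $r=2$ and $N=5$ such that $\cF$ vanishes on a non-affine convex function.
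\end{prop}

\begin{proof}
On $[0,1]$ take the four weights
\[
1+11s,\qquad4-3s,\qquad2-s,\qquad3-s .
\]
Their product $p_1$ satisfies $p_1(0)=p_1(1)=24$. Put
\[
\Phi_1=24\,s(1-s)(s^2-3s+1)^2 .
\]
Then $\Phi_1'(0)=24$, $\Phi_1'(1)=-24$ and $-\Phi_1''=24Q$, where
\[
Q=30s^4-140s^3+204s^2-102s+14 .
\]
Define rational numbers $S_1$ and $\kappa_j$ by the partial fraction expansion
\[
\frac{24Q}{p_1}=S_1+\sum_{j=1}^4\frac{\kappa_j}{\ell_j}.
\]
At the zeros of the four weights we have
\[
Q(-1/11)>0,\qquad Q(4/3)=98/27,\qquad Q(2)=-14,\qquad Q(3)=194 .
\]
At the same points, the product of the other three weights has sign $+,+,-,+$. Hence all $\kappa_j>0$.

We obtain a weighted interval $\cP_1$ with $n_1=5$ and profile $\Phi_1$. By Lemma \ref{profile}, it is stable off the point $\rho=(3-\sqrt5)/2$, and $\cF_1((\rho-s)_+)=0$.

Let $T$ be a large integer. Suspend $\cP_1$ and $\mathrm{pt}_\kappa$ over $[-1,1]$, with $t_1=T+\tau$ and $t_2=T-\tau$. Then
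\[
w=(T+\tau)^5(T-\tau),\qquad\Lambda=S(\cP)-\frac{S_1}{T+\tau}+\frac{\kappa}{T-\tau}.
\]
Write $\langle\cdot\rangle$ for the average with respect to $w\,d\tau$. Since $w/T^6=1+4\tau/T+O(T^{-2})$, we have $\bar\tau:=\langle\tau\rangle=4/(3T)+O(T^{-2})$. The condition $\cF_0(\tau-\bar\tau)=0$ is a linear equation for $\kappa$ with rational coefficients. After division by $\int w\,d\tau$, it reads
\[
\frac8{3T}+O(T^{-2})=\kappa\Bigl(\frac1{3T^2}+O(T^{-3})\Bigr).
\]
Its solution $\kappa=8T+O(1)$ is positive. For this $\kappa$, the oscillation of $\Lambda$ is $O(1/T)$, and $\cF_0(1)=0$ gives $\langle\Lambda\rangle\to1$. So $\Lambda>0$ for large $T$.

The resulting polygon is $\{(\tau,x):|\tau|\le1,\ 0\le x\le T+\tau\}$. Its weights include $T-\tau$ and $T+\tau+11x$, so it is full. By Lemmas \ref{profile} and \ref{suspension}, it is stable off the line $x=\rho(T+\tau)$, which has no rational normal vector. Finally, $\cF$ vanishes on $(\rho(T+\tau)-x)_+$.
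\end{proof}

To remove the vector fields we need a symmetric example.

\begin{prop}\label{second}
There is a full and rationally stable weighted polytope with $r=7$ and $N=12$ such that $\cF$ vanishes on a non-affine convex function. It is preserved by a finite group $\Gamma$ of signed permutation matrices which permutes the pairs $(\ell_j,\kappa_j)$ and fixes no nonzero vector.
\end{prop}

\begin{proof}
\emph{Step 1.} For rational $\sigma$ with $|\sigma|<1/2$, let $\mathcal Q_\sigma$ be the interval $[-1,1]$ with the weights $2\pm y$, both with $\kappa=3/4-11\sigma/12>0$. Then $n(\mathcal Q_\sigma)=3$ and $S(\mathcal Q_\sigma)=\sigma$. Its functional vanishes on affine functions by symmetry, and
\[
\sigma+\frac{4\kappa}{4-y^2}\ge\frac34+\frac\sigma{12}>0 .
\]
By Lemma \ref{profile}, $\mathcal Q_\sigma$ is stable off the empty set.

\emph{Step 2.} Let $1<a<b$ be rational. Over $s\in[-1,1]$, suspend two copies of $\mathrm{pt}_\kappa$ with $t=a\pm s$ and two copies of $\mathcal Q_\sigma$ with $t=b\pm s$. Call the result $\mathcal S$. Here \eqref{radial} becomes
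\[
w=(a^2-s^2)(b^2-s^2)^3,\qquad\Lambda=S(\mathcal S)+\frac{2a\kappa}{a^2-s^2}-\frac{2b\sigma}{b^2-s^2}.
\]
Put $\rho=1/\sqrt2$. We choose $b,a,\kappa,\sigma$ so that the interior zeros of the profile are $\pm\rho$.

Look for an even polynomial $\Psi$ with
\[
\Psi''=(1-s^2/b^2)^2q(s),\qquad q=-120s^4+q_2s^2+q_0,\qquad\Psi(1)=\Psi(\rho)=\Psi'(\rho)=0 .
\]
Since $\rho^2\in\Q$, these are three rational linear equations for $\Psi(0),q_0,q_2$. At $1/b=0$ they have the unique solution
\[
\Psi_\infty=(1-s^2)(2s^2-1)^2,\qquad\text{with }\ \Psi_\infty'(1)=-2,\quad\Psi_\infty''(1)=-34 .
\]
So for large rational $b$ there is a rational solution $\Psi$, and the polynomial $\Psi/\Psi_\infty$ tends to $1$ as $b\to\infty$. Fix $b$ so large that $\Psi/\Psi_\infty>0$ on $[-1,1]$ and $q(1)<0$.

Put $\Phi=k\Psi$, where $k=-w(1)/\Psi'(1)>0$. Partial fractions in $s^2$ give
\[
-\frac{\Phi''}{w}=\mathrm{const}+\frac{\gamma_1}{a^2-s^2}+\frac{\gamma_2}{b^2-s^2},\qquad
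\gamma_1=\frac{-k\,q(a)}{b^4(b^2-a^2)},\quad\gamma_2=\frac{k\,q(b)}{b^4(b^2-a^2)} .
\]
As $a\downarrow1$ we have $k\to0$. For $a$ close to $1$, therefore, $\kappa=\gamma_1/(2a)$ is positive and $\sigma=-\gamma_2/(2b)$ satisfies $|\sigma|<1/2$.

The function $\Phi$ has the boundary values required in Lemma \ref{profile}. So the constant above is $S(\mathcal S)$, and $\Phi$ is the profile. By Lemma \ref{suspension}, $\mathcal S$ is stable off $\{s=\pm\rho\}$, and its functional vanishes on $(\rho-s)_+$. It has $r=3$ and $N=6$.

\emph{Step 3.} Dilate $\mathcal S$ by an integer $d$ so that its vertices become integral, replacing each $(\ell,\kappa)$ by $(d\,\ell(\cdot/d),\kappa)$. This only rescales the functional. Suspend two copies of the result over $\tau\in[-1,1]$, with $t_1=T+\tau$ and $t_2=T-\tau$.

By symmetry $\cF_0(\tau)=0$, and $\Lambda\to1$ uniformly as $T\to\infty$. Use the linear coordinates $(\tau;s_1,x_1^+,x_1^-;s_2,x_2^+,x_2^-)$ on $\R^7$. For large $T$, the suspension is stable off the four hyperplanes $s_i=\pm d\rho\,t_i(\tau)$, none of which has a rational normal vector. Moreover, $\cF$ vanishes on $(d\rho\,t_1-s_1)_+$.

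The twelve weights are
\[
da\,t_i\pm s_i,\qquad2(db\,t_i+s_i)\pm x_i^+,\qquad2(db\,t_i-s_i)\pm x_i^-\qquad(i=1,2),
\]
so the weighted polytope is full. Let $\Gamma$ be generated by the following maps:
\begin{itemize}
\item the sign changes of the four coordinates $x_i^\pm$;
\item the two maps $(s_i,x_i^+,x_i^-)\mapsto(-s_i,x_i^-,x_i^+)$;
\item the map which sends $\tau$ to $-\tau$ and exchanges the two copies.
\end{itemize}
These preserve all the data and have no common nonzero fixed vector.
\end{proof}

\section{Real K-Stability versus Existence of cscK Metrics}\label{versus}

Multiplying a toric bundle by a polarized curve of genus at least two amounts, numerically, to adding a constant weight. This only rescales $\cF$. Also, none of the properties below changes when $L$ is replaced by a multiple, so we may take $L$ to be a line bundle.

\begin{thm}\label{seven}
Let $(X,L)$ be the product of the toric bundle given by Proposition \ref{first} with $n-7\ge0$ polarized curves of genus at least two. Every real test configuration for $(X,L)$ has $\DF\ge0$, with equality only for those of product type. The class $c_1(L)$ contains no extremal K\"ahler metric.
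\end{thm}

\begin{proof}
The first assertion is Corollary \ref{polystable}(2). Semistability implies that $\cF$ vanishes on affine functions. It also vanishes on a non-affine convex function, so Fact \ref{jubert} gives the second assertion.
\end{proof}

\begin{thm}\label{twenty}
For every $n\ge20$ there is a smooth polarized variety $(Y,L_Y)$ of dimension $n$ such that $H^0(Y,T_Y)=0$, every nontrivial real test configuration has $\DF>0$, and $c_1(L_Y)$ contains no cscK metric.
\end{thm}

\begin{proof}
Take the $19$-dimensional toric bundle given by Proposition \ref{second}, using the same pointed curve $(C_j,q_j)$ for all indices in one $\Gamma$-orbit. The group $\Gamma$ acts on the graded ring \eqref{sections}, through its action on the weights $x$ and by permuting the curves. Hence it acts on the polarized bundle.

Choose a connected \'etale Galois cover $C\to C/\Gamma$ of a curve of sufficiently large genus, and pull back a polarization from $C/\Gamma$. Let $(X,L)$ be the product of the bundle with $C$ and with $n-20$ further polarized curves of genus two, on which $\Gamma$ acts trivially. Then $\Gamma$ acts freely on $X$. Put $Y=X/\Gamma$, and let $L_Y$ be the descended polarization.

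A cscK metric in $c_1(L_Y)$ would lift to one in $c_1(L)$. This contradicts Fact \ref{jubert}.

Next we consider vector fields. All base curves have genus at least two, so every vector field on $X$ is vertical. The bundle $\pi_*T_{X/B}$ is a direct sum of line bundles attached to torus weights, and its weight zero part is the trivial bundle with fibre $\operatorname{Lie}\mathbb G_m^7$.

The vector $\sum_ja_j$ is $\Gamma$-invariant, hence zero. Since the $a_j$ span, every nonzero weight has negative degree on some $C_j$, so its line bundle has no sections. Therefore $H^0(X,T_X)=\operatorname{Lie}\mathbb G_m^7$. This space has no nonzero $\Gamma$-invariant element, and thus $H^0(Y,T_Y)=0$.

Finally, let $(\cY,\cL)$ be a real test configuration for $(Y,L_Y)$. Let $f\colon\cX\to\cY$ be the normalization in the function field of $X\times\PP^1$. It is \'etale away from the central fibre, so the Hurwitz formula gives $K^{\log}_{\cX}=f^*K^{\log}_{\cY}$. By Theorem \ref{rigid},
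\[
\DF(\cY,\cL)\ge\MNA(\cY,\cL)=\MNA(\cX,f^*\cL)\ge0 .
\]
Suppose that $\DF(\cY,\cL)=0$. By Corollary \ref{polystable}(1), exactly one component of $\cX_0$ has positive mass, and its valuation is some $v_\xi$. This component is $\Gamma$-invariant, so $\xi=0$. The same corollary shows that $(\cX,f^*\cL)$ is trivial. Hence so is $(\cY,\cL)$.
\end{proof}

\end{document}
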